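\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{assertion}{Assertion}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bq}{\mathbf{q}}
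\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ahom}{\bar{\mathbf{a}}}
\newcommand{\shom}{\bar{\mathbf{s}}}
\newcommand{\khom}{\bar{\mathbf{k}}}
\newcommand{\Ahom}{\overline{\mathbf{A}}}
\newcommand{\cu}{\square}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\KS}{K_{\Psi_{\cS}}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dist}{dist}

\title{A sharp mixing threshold for polynomial homogenization\\ in high contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of growth of the homogenization length scale for elliptic equations of contrast~$\Pi$ whose coefficients satisfy the concentration for sums condition with exponent $\nu\in(0,\frac d2]$. Under this condition, Armstrong and Kuusi proved the upper bound $\exp(C\log^2\Pi)$. A polynomial bound was known for fields with a finite range of dependence. We show that the length scale is at most polynomial in~$\Pi$ whenever $\nu>\frac{d-1}2$, and that for every $\nu\le\frac{d-1}2$ the quasi-polynomial bound is attained, by a scalar two-phase medium. If the law has cubic symmetry, or if covariances decay algebraically, then the polynomial bound persists below the threshold.
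\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{High contrast and long-range dependence}

Let $d\ge2$ and let $\ba(\cdot)$ be a stationary random field of $d\times d$ matrices. On large scales, the equation
\[
-\nabla\cdot\ba(x)\nabla u=0
\]
behaves like one with a constant, deterministic matrix~$\ahom$. This paper asks how large these scales must be when the ellipticity contrast~$\Pi$ of the field is large.

The quantitative theory at fixed contrast~\cite{GO,AS,AKM} gives bounds which are exponential in a power of~$\Pi$. Armstrong and Kuusi~\cite[Theorem~B]{AK} lowered this to
\begin{equation}\label{e.AK}
\exp\bigl(C\log^2(1+\Pi)\bigr),
\end{equation}
and Lau~\cite{Lau} extended their theory to parabolic equations. The bound~\eqref{e.AK} holds under a flexible mixing hypothesis, \emph{concentration for sums}, which is recalled as~\ref{P3} below. Roughly, it says that if a cube is cut into $N^d$ equal subcubes, each carrying a bounded local random variable, then the average of these variables fluctuates by at most~$N^{-\nu}$. A finite range of dependence gives $\nu=\frac d2$, and long-range correlations give smaller values. For fields with a finite range of dependence, Armstrong, Kuusi and Loher~\cite{AKL} recently replaced~\eqref{e.AK} by a power of~$\Pi$, answering a question of~\cite{AK,AKicm}. This left open the true order of the length scale under the hypotheses of~\cite[Theorem~B]{AK}. We find that it depends on~$\nu$.

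To state the result, let $\shom$ and $\khom$ be the symmetric and skew parts of~$\ahom$, and set
\begin{equation}\label{e.tilde}
Q\coloneqq(|\shom^{-1}|\,\shom)^{1/2},\qquad E_r\coloneqq QB_r,\qquad
\tilde\ba_r(y)\coloneqq\shom^{-1/2}\bigl(\ba(rQy)-\khom\bigr)\shom^{-1/2}.
\end{equation}
Thus $\tilde\ba_r$ is the field seen in coordinates in which the ellipsoid~$E_r$ is the unit ball and the homogenized operator is the Laplacian. Let $u_e$ solve $\nabla\cdot\tilde\ba_r\nabla u_e=0$ in~$B_1$ with boundary values $e\cdot y$. We measure the relative homogenization error at scale~$r$ by
\[
\Err(r)\coloneqq\max_{|e|=1}\|\tilde\ba_r\nabla u_e-e\|_{H^{-1/4}(B_1)}.
\]

\begin{theoremA}[The threshold]\label{t.A}
There exist $K_0(d)<\infty$ and $\delta_0(d)>0$ with the following property. Fix $\nu\in(0,\frac d2]$, $K\ge K_0$ and $\delta\in(0,\delta_0)$. Consider all $\Z^d$-stationary symmetric fields with $\Id\le\ba\le\Pi\,\Id$ which satisfy~\ref{P3} with exponent~$\nu$, $\beta=0$ and $K_\Psi=K$. Let $L_*(\Pi)$ be the infimum of those $L\ge1$ such that, for all these fields,
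\[
\P[\Err(r)>\delta]\le\tfrac14\qquad\text{for every } r\ge L.
\]
Then, as $\Pi\to\infty$,
\[
\log L_*(\Pi)\asymp
\begin{cases}
\log\Pi&\text{if }\nu>\frac{d-1}2,\\[2pt]
\log^2\Pi&\text{if }\nu\le\frac{d-1}2.
\end{cases}
\]
\end{theoremA}

The new assertions are the upper bound in the first case and the lower bound in the second. The threshold comes from anisotropy. Coarse-graining must be done in boxes adapted to the effective diffusivity, which can be needles of eccentricity~$\Pi^{1/2}$, whereas the mixing hypothesis concerns Euclidean cubes. A cube contains $N^{d-1}$ parallel rows of subcubes, and cancellations between different rows already account for a factor $N^{-(d-1)/2}$. Only a larger exponent forces some averaging inside a single row.

\subsection{The assumptions and the statement of the main results}

We use the setting of~\cite{AK}. Write $\ba=\bs+\bk$ with $\bs$ symmetric positive definite and $\bk$ skew, and put
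\begin{equation}\label{e.block}
\bA[\ba]\coloneqq\begin{pmatrix}\bs+\bk^t\bs^{-1}\bk&-\bk^t\bs^{-1}\\-\bs^{-1}\bk&\bs^{-1}\end{pmatrix},
\qquad
\bR\coloneqq\begin{pmatrix}0&\Id\\\Id&0\end{pmatrix}.
\end{equation}
We always assume that $\bA[\ba(\cdot)]$ is locally integrable. For a bounded Lipschitz domain~$U$, let $\mathcal A(U)$ be the space of finite-energy solutions in~$U$, as in~\cite[Section~2.1]{AK}. The \emph{coarse-grained matrix} $\bA(U)$ is the symmetric $2d\times2d$ matrix such that, for all $\xi=(\xi_1,\xi_2)\in\R^{2d}$,
\begin{equation}\label{e.J}
J(U,\xi)\coloneqq\max_{v\in\mathcal A(U)}\fint_U\Bigl(-\frac12\nabla v\cdot\bs\nabla v+\xi_1\cdot\ba\nabla v+\xi_2\cdot\nabla v\Bigr)=\frac12\,\xi\cdot(\bA(U)+\bR)\xi .
\end{equation}

Let $\cu_m\coloneqq(-\frac123^m,\frac123^m)^d$, let $T_z\ba\coloneqq\ba(\cdot+z)$, and let $\mathcal F(U)$ be the $\sigma$-field generated by $\ba|_U$. For a random variable~$X$, set
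\[
|\mathrm D_UX|(\ba)\coloneqq\limsup_{t\downarrow0}\frac1{2t}\sup\bigl(X(\ba_1)-X(\ba_2)\bigr),
\]
the supremum being over fields with $(1-t\mathbf 1_U)\bA[\ba]\le\bA[\ba_i]\le(1+t\mathbf 1_U)\bA[\ba]$. We call~$X$ \emph{admissible for~$U$} if it is $\mathcal F(U)$-measurable, $\E[X]=0$, $|X|\le1$ and $|\mathrm D_UX|\le1$. A \emph{tail function} is a nondecreasing $\Psi:\R_+\to[1,\infty)$ together with a constant $K_\Psi\ge3$ such that $t\Psi(t)\le\Psi(K_\Psi t)$ for all $t\ge1$.

The following are the hypotheses of~\cite[Theorem~B]{AK}, with the second one in the block form derived in~\cite[Section~2.6]{AK}.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P1}\emph{Stationarity.} The law~$\P$ is invariant under $T_z$ for all $z\in\Z^d$.

\item\label{P2}\emph{Coarse-grained ellipticity.} There are $0<\lambda_0\le\Lambda_0$, $\gamma\in[0,1)$, a tail function~$\Psi_\cS$ and a random variable $\cS\ge0$, with $\P[\cS>t]\le1/\Psi_\cS(t)$ for $t>0$, such that $3^m\ge\cS$ implies
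\begin{equation}\label{e.P2}
\bA(z+\cu_k)\le3^{\gamma(m-k)}\begin{pmatrix}2\Lambda_0\Id&0\\0&2\lambda_0^{-1}\Id\end{pmatrix}
\qquad\text{for all }k\le m,\ z\in3^k\Z^d\cap\cu_m.
\end{equation}

\item\label{P3}\emph{Concentration for sums.} There are $\beta\in[0,1)$, $\nu\in(0,\frac d2]$ and a tail function~$\Psi$ such that, whenever $m,n\in\N$ satisfy $\beta m<n<m$ and each $X_z$ is admissible for $z+\cu_n$,
\[
\P\Bigl[\,\Bigl|\avg_{z\in3^n\Z^d\cap\cu_m}X_z\Bigr|\ge t3^{-\nu(m-n)}\Bigr]\le\frac1{\Psi(t)}\qquad\text{for all }t\ge1.
\]
\end{enumerate}
We also consider two optional hypotheses.
\begin{enumerate}[label=(P\arabic*),resume]
\item\label{P4}\emph{Cubic symmetry.} For each signed permutation matrix~$O$, the field $O^t\ba(O\,\cdot)O$ has law~$\P$.

\item\label{P5}\emph{Decay of covariances.} There is $\eta\in(0,\frac14]$ such that
$|\E[X_zX_{z'}]|\le K_\Psi^2(3^{-n}|z-z'|)^{-2\eta}$ for all $z\ne z'$ and all families $\{X_z\}$ as in~\ref{P3}.
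\end{enumerate}
We write
\[
\Pi\coloneqq\Lambda_0/\lambda_0,\qquad\mu\coloneqq(\nu-\gamma)(1-\beta),\qquad\alpha\coloneqq(\min\{\nu,1\}-\gamma)(1-\beta),\qquad\Ahom\coloneqq\bA[\ahom].
\]

\begin{theoremA}[Homogenization at a polynomial scale]\label{t.B}
Assume~\ref{P1},~\ref{P2} and~\ref{P3} with $\nu>\gamma$, and one of the following:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\nu>\frac{d-1}2$, in which case $\eta\coloneqq\nu-\frac{d-1}2$;
\item \ref{P4} holds, in which case $\eta\coloneqq\min\{\nu,\frac12\}$;
\item \ref{P5} holds with exponent~$\eta$.
\end{enumerate}
Let $s\in(\frac\gamma2,\frac12)$ and $\rho\coloneqq s+\frac\gamma2$. There exist $C<\infty$ and $\theta>0$, depending only on $(d,\gamma,s)$ and a lower bound for~$\alpha$, and a random variable $\X\ge1$, such that the following statements hold with
\begin{equation}\label{e.L}
L\coloneqq\KS^{C}\,(1+\Pi)^{C\eta^{-1}\log K_\Psi}.
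\end{equation}
\begin{itemize}
\item\underline{The length scale}. For every $t\ge1$,
\begin{equation}\label{e.tail}
\P[\X>Lt]\le\frac1{\Psi(t^\mu)}+\frac1{\Psi_\cS(Lt)}.
\end{equation}

\item\underline{The coarse-grained matrices}. If $3^m\ge\X$, $k\le m$ and $z\in3^k\Z^d\cap\cu_m$, then
\[
\bA(z+\cu_k)\le\bigl(1+(3^m/\X)^{-\theta}3^{\rho(m-k)}\bigr)\Ahom.
\]

\item\underline{The Dirichlet problem}. Let $U\subseteq B_1$ be a Lipschitz domain, $g\in W^{1,\infty}(U)\cap H^{1+s}(U)$ and $r\ge\X$. If $\nabla\cdot\tilde\ba_r\nabla u=0$ and $\Delta h=0$ in~$U$, both with boundary values~$g$, then
\[
\|\nabla u-\nabla h\|_{H^{-s}(U)}+\|\tilde\ba_r\nabla u-\nabla h\|_{H^{-s}(U)}\le C(U,s,d)\,(r/\X)^{-\theta/2}\|\nabla g\|_{H^s(U)}.
\]

\item\underline{Large-scale regularity}. If $\X\le r\le R$ and $u\in\mathcal A(E_R)$, then
\[
\fint_{E_r}\nabla u\cdot\bs\nabla u\le C\fint_{E_R}\nabla u\cdot\bs\nabla u.
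\]
\end{itemize}
\end{theoremA}

The tail~\eqref{e.tail} is that of~\cite[Theorem~B]{AK}, where $L=\exp(C\log(1+\Pi K_\Psi\KS)\log(1+\Pi))$. A unit range of dependence falls under~(i), with $\eta=\frac12$ and $K_\Psi=C(d)$, so the polynomial bound of~\cite{AKL} is a special case. The next theorem shows that~(i) cannot be weakened.

\begin{theoremA}[A medium with a quasi-polynomial length scale]\label{t.C}
There exist $c(d)>0$ and $C(d)<\infty$ such that, for every $\Pi\ge C$, there is a stationary scalar field with values in $\{1,\Pi\}$ and the following properties.
\begin{itemize}
\item\underline{Mixing}. For every $\eta\in[0,\frac12]$, assumption~\ref{P3} holds with
\[
\beta=0,\qquad\nu=\tfrac{d-1}2+\eta,\qquad\Psi(t)=\max\bigl\{1,\tfrac12\exp(c\,\Pi^{-6\eta}t^2)\bigr\},\qquad K_\Psi=C\,\Pi^{3\eta}.
\]
\item\underline{Failure of homogenization}. There is $r\ge\exp(c\log^2\Pi)$ such that $\P[\Err(r)\ge c]\ge\frac12$.
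\end{itemize}
\end{theoremA}

For $\eta=0$ the mixing parameters do not depend on~$\Pi$, so~\eqref{e.AK} is optimal for all $\nu\le\frac{d-1}2$. For $\eta>0$ and large~$K$, choose~$\Pi$ so that $C\Pi^{3\eta}=K$. Then $r\ge\Pi^{c\eta^{-1}\log K}$. Hence the exponent $\eta^{-1}\log K_\Psi$ in~\eqref{e.L} has the best possible order among bounds valid for all~$\Pi$, and no bound of the form $(\Pi K_\Psi\KS)^C$ follows from \ref{P1}--\ref{P3}, for any~$\nu$. We do not identify the exact power of~$\Pi$ for fixed $\eta>0$ and~$K_\Psi$.

\subsection{Overview of the proofs}

We summarize the argument in four informal assertions.

\begin{assertion}
Assumption~\ref{P3} implies a law of large numbers, with exponent $\nu-\frac{d-1}2$, in convex domains of arbitrary eccentricity.
\end{assertion}

This is Lemma~\ref{l.thin}. We place translates of the domain side by side, give them random signs, and apply~\ref{P3} in the cube that they occupy.

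\begin{assertion}
A deterministic matrix~$\bE_t$ which essentially dominates the coarse-grained matrices can be moved halfway to their mean, at the cost of a number of scales independent of~$\Pi$.
\end{assertion}

This is Proposition~\ref{p.step}. Since~\ref{P3} applies only to bounded variables, it does not contract moments as independence does. We compensate by lowering~$\bE_t$ slowly. To exceed $3\cdot2^k\bE_t$, a matrix must also exceed the bound obtained $k$ steps earlier, and averaging over the intervening scales makes this very unlikely.

\begin{assertion}
After $O(\log\Pi)$ steps the mean is close to~$\bE_t$, and then $\bE_t$ has bounded contrast.
\end{assertion}

This follows from a pigeonhole argument for $\det\bE_t$ and the deterministic Proposition~\ref{p.rigid}. At bounded contrast the estimates of~\cite{AK} are polynomial, and we use them in Section~\ref{s.quant} to finish the proof of Theorem~\ref{t.B}.

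\begin{assertion}
A nested system of wires can be cut so that no Euclidean cube can tell whether a much larger region around it conducts.
\end{assertion}

In the construction of Section~\ref{s.example}, each level of wires uses up only a constant factor of the contrast, while consecutive levels are a factor~$\Pi^{1/4}$ apart. There is room for $c\log\Pi$ levels.

Several ingredients are borrowed. The comparison of dual subadditive quantities goes back to~\cite{AS}. Boxes adapted to a matrix geometric mean, the determinant pigeonhole and the coarse-grained div--curl argument are from~\cite{AK}. The plan of changing the geometry gradually, keeping estimates from earlier scales, and using a single determinant count and a single div--curl argument is that of~\cite{AKL}, where it is carried out using independence. The first two assertions are what allow us to follow this plan under~\ref{P3}. The device behind the fourth is the masking of a bit by an independent random sign. Related parity constructions for percolation appear in~\cite{BGP}.

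\subsection{Notation}

We write $(f)_U\coloneqq\fint_Uf$, $\avg$ for the mean over a finite set, $\|\cdot\|_p$ for the norm of~$L^p(\P)$, and $|\cdot|$ for the spectral norm. The space $H^{-s}(U)$ is the dual of~$H^s(U)$. A \emph{positive} matrix is a symmetric positive definite one. For a positive $2d\times2d$ matrix~$\bE$, we set
\[
|\bB|_\bE\coloneqq|\bE^{-1/2}\bB\bE^{-1/2}|,\qquad\bE_*\coloneqq\bR\bE^{-1}\bR,\qquad\Theta(\bE)\coloneqq|\bE|_{\bE_*},
\]
and call $\Theta(\bE)$ the \emph{contrast} of~$\bE$. A \emph{box} is a set $P=\bq\cu_0$ with $\bq$ invertible, and $\cD_j(P)$ is the family of $3^{dj}$ translates of $3^{-j}P$ which tile it. Convex domains are open and bounded. For such a domain~$U$, we let $[U:P]$ be the largest $D>0$ such that $U$ contains a translate of~$DP$. Note that $[U:P']\ge[U:P][P:P']$.

Every tail function satisfies
\begin{equation}\label{e.Psi}
\Psi(K_\Psi^jt)\ge t^j\Psi(t)\quad\text{and}\quad\Psi(K_\Psi Bt)\ge B\Psi(t)\qquad\text{for }t,B\ge1,\ j\in\N.
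\end{equation}
In Sections~\ref{s.cg}--\ref{s.quant} we multiply~$\ba$ by a constant so that $\lambda_0\Lambda_0=1$. This does not affect the assumptions or conclusions of Theorem~\ref{t.B}, and the matrix in~\eqref{e.P2} becomes $2\Pi^{1/2}\Id$. Constants in these sections have the dependence stated in Theorem~\ref{t.B}.

\section{Coarse-graining in a variable geometry}\label{s.cg}

\subsection{Basic properties of the coarse-grained matrices}

We recall some facts from~\cite[Section~2.3]{AK}. The matrix $\bA(U)$ is positive and $\mathcal F(U)$-measurable. For every countable partition $\{U_i\}$ of~$U$ up to a null set,
\begin{equation}\label{e.sub}
\bA(U)_*\le\bA(U)\le\sum_i\frac{|U_i|}{|U|}\bA(U_i).
\end{equation}
Fix~$\xi$, let $v_U$ be the maximizer in~\eqref{e.J}, and write $X[v]\coloneqq(\nabla v,\ba\nabla v)$. Then
\begin{equation}\label{e.mean}
(X[v_U])_U=(\bR\bA(U)+\Id)\xi,\qquad\fint_U|\bs^{1/2}\nabla v_U|^2=2J(U,\xi).
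\end{equation}
For every box~$P$ and $j\ge0$,
\begin{equation}\label{e.response}
\avg_{V\in\cD_j(P)}\fint_V|\bs^{1/2}\nabla(v_P-v_V)|^2=\avg_{V\in\cD_j(P)}\xi\cdot(\bA(V)-\bA(P))\xi .
\end{equation}
For every $w\in\mathcal A(U)$,
\begin{equation}\label{e.energy}
|(X[w])_U|^2\le2|\bA(U)|\fint_U|\bs^{1/2}\nabla w|^2.
\end{equation}
Finally, a pointwise inequality $\bA[\ba_1]\le t\bA[\ba_2]$ in~$U$ passes to the coarse-grained matrices.

We use the last fact to truncate. Given a positive matrix~$\bE$ and $\tau\ge1$, put $Y\coloneqq|\bA(U)|_\bE$ and
\begin{equation}\label{e.trunc}
\bB_\tau(U)\coloneqq\min\{1,(2-Y/\tau)_+\}\,\bE^{-1/2}\bA(U)\bE^{-1/2}.
\end{equation}
A perturbation of relative size~$t$ changes both $Y$ and $\bE^{-1/2}\bA(U)\bE^{-1/2}$ by at most~$tY$. Hence every entry of $(\bB_\tau(U)-\E[\bB_\tau(U)])/(6\tau)$ is admissible for~$U$.

\subsection{The geometry attached to a positive matrix}\label{ss.geom}

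The geometric mean $\bE\#\bF$ of two positive matrices is the positive solution~$\bM$ of $\bM\bE^{-1}\bM=\bF$. It is symmetric and monotone in its arguments, and it commutes with inversion and with congruences~\cite{Ando}. Therefore $\bM\coloneqq\bE\#\bE_*$ satisfies $\bM_*=\bM$, that is, $\bM\bR\bM=\bR$. Define
\[
\mm=\mm(\bE)\coloneqq\bM_{22}^{-1},\qquad\bh\coloneqq-\mm\bM_{21}.
\]
The lower right block of the identity $\bM\bR\bM=\bR$ says that $\bh$ is skew. The upper right block then gives $\bM=\bA[\mm+\bh]$. By monotonicity,
\begin{equation}\label{e.m.stable}
\tfrac12\bE\le\bE'\le2\bE\quad\Longrightarrow\quad\tfrac12\mm(\bE)\le\mm(\bE')\le2\mm(\bE).
\end{equation}

For $r>0$, consider the field $\hat\ba(y)\coloneqq\mm^{-1/2}(\ba(r\mm^{1/2}y)-\bh)\mm^{-1/2}$. Changing variables in~\eqref{e.J} shows that its coarse-grained matrices are
\begin{equation}\label{e.change}
\hat\bA(V)=\bT^t\bA(r\mm^{1/2}V)\bT,\qquad\bT\coloneqq\begin{pmatrix}\mm^{-1/2}&0\\\bh\mm^{-1/2}&\mm^{1/2}\end{pmatrix}.
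\end{equation}
We have $\bT^t\bR\bT=\bR$ and $\bT^t\bM\bT=\Id$. By the first identity, congruence by~$\bT$ commutes with $\bE\mapsto\bE_*$ and preserves the contrast. By the second, $\hat\bE\coloneqq\bT^t\bE\bT$ satisfies $\hat\bE\#\hat\bE_*=\Id$, that is, $\hat\bE_*=\hat\bE^{-1}$. Thus
\begin{equation}\label{e.normal}
\hat\bE\bR=\bR\hat\bE,\qquad\Theta(\bE)=|\hat\bE|^2,\qquad\bE\le\Theta(\bE)^{1/2}\bA[\mm+\bh].
\end{equation}

\subsection{Convex domains}

\begin{lemma}[Whitney decomposition]\label{l.whitney}
Let $U$ be a convex domain and $P=\bq\cu_0$ a box with $[U:P]\ge D\ge1$. Up to a null set, $U$ is a disjoint union of cells $\bq(z+\cu_{-j})$ with $j\ge0$ and $z\in3^{-j}\Z^d$. For each $j\ge1$, the cells of generation~$j$ have total volume at most $6d\,3^{-j}D^{-1}|U|$.
\end{lemma}

\begin{proof}
Take the maximal cells contained in~$U$. If $x$ lies in one of generation $j\ge1$, then the parent of this cell is not contained in~$U$, so $x+6\cdot3^{-j}P\not\subseteq U$. Let $x_0+DP\subseteq U$ and $t\coloneqq6\cdot3^{-j}/D$. We may assume $t<1$. By convexity, $x_0+(1-t)(U-x_0)+tDP\subseteq U$. Hence $x\notin x_0+(1-t)(U-x_0)$, and the complement of this set in~$U$ has volume at most $dt|U|$.
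\end{proof}

\begin{lemma}[A crude moment bound]\label{l.crude}
Assume~\ref{P1} and~\ref{P2}. For every $q\in[1,\infty)$ there is $C(q,\gamma,d)$ such that, for every convex domain~$U$,
\[
\bigl\||\bA(U)|\bigr\|_q\le C\,\Pi^{1/2}\max\bigl\{1,\KS^C/[U:\cu_0]\bigr\}^\gamma.
\]
\end{lemma}

\begin{proof}
By~\eqref{e.Psi}, $\|\cS\|_q\le\KS^C$. Any triadic cube $z+\cu_k$ can be moved by an integer translation into $\cu_{\max\{k,0\}}$, where~\eqref{e.P2} bounds its matrix by $2\Pi^{1/2}(3^{-k}\max\{3^k,1,3\cS\})^\gamma$. This proves the claim for triadic cubes. In general, choose~$k$ with $1\le[U:\cu_k]<3$ and use Lemma~\ref{l.whitney}, subadditivity and Minkowski's inequality. The resulting series converges since $\gamma<1$.
\end{proof}

\subsection{A deterministic bound on the contrast}

If the coarse-grained matrices in an adapted box are nearly independent of position and scale, then their contrast is bounded. The proof is a deterministic version of the div--curl argument in~\cite[Section~3.2]{AK}.

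\begin{proposition}\label{p.rigid}
For every $\rho\in(0,1)$ there is $\delta(\rho,d)\in(0,\frac1{10}]$ with the following property. Let $\bE$ be positive and $P=r\,\mm(\bE)^{1/2}G\cu_0$, where $r>0$ and $|G|,|G^{-1}|\le2$. If some coefficient field satisfies
\begin{equation}\label{e.flat}
|\bA(V)-\bE|_\bE\le\delta3^{\rho j}\qquad\text{for all }j\ge0\text{ and }V\in\cD_j(P),
\end{equation}
then $\Theta(\bE)\le100$.
\end{proposition}

\begin{proof}
By Section~\ref{ss.geom} we may assume that $P=G\cu_0$, that $\bE$ commutes with~$\bR$, and that $\Theta(\bE)=\lambda^2$ with $\lambda\coloneqq|\bE|$. Suppose that $\lambda>10$. Choose a unit vector~$\xi$ with $\bE\xi=\lambda\xi$ and $\bR\xi=\pm\xi$, and put
\[
v\coloneqq v_P,\qquad X\coloneqq X[v],\qquad Z=(Z_1,Z_2)\coloneqq(\bR\bE+\Id)\xi=(1\pm\lambda)\xi.
\]
Then $|Z|\le2\lambda$ and, by~\eqref{e.mean} and~\eqref{e.flat},
\begin{equation}\label{e.Z}
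|Z_1\cdot Z_2|=\tfrac12|Z\cdot\bR Z|\ge\tfrac25\lambda^2,\qquad\fint_P|\bs^{1/2}\nabla v|^2\le(1+\delta)\lambda+1\le\tfrac65\lambda.
\end{equation}

\emph{Step 1.} We show that $X$ is weakly close to~$Z$. With $\delta_j\coloneqq\delta3^{\rho j}$, we claim that
\begin{equation}\label{e.weak}
\avg_{V\in\cD_j(P)}|(X)_V-Z|^2\le18\,\delta_j\lambda^2.
\end{equation}
Note that $|\bA(V)-\bE|\le\delta_j\lambda$. If $\delta_j\le1$, then~\eqref{e.mean} gives $|(X[v_V])_V-Z|\le\delta_j\lambda$, while~\eqref{e.energy} and~\eqref{e.response} give $\avg_V|(X[v-v_V])_V|^2\le8\delta_j\lambda^2$. If $\delta_j>1$, then~\eqref{e.energy} and~\eqref{e.Z} give $\avg_V|(X)_V|^2\le5\delta_j\lambda^2$. In both cases~\eqref{e.weak} follows. In terms of the seminorms
\[
[F]_t\coloneqq\sum_{j\ge0}3^{-tj}\Bigl(\avg_{V\in\cD_j(P)}|(F)_V|^2\Bigr)^{1/2},
\]
we deduce that $[X]_t<\infty$ for all $t>\rho/2$, and that $[X-Z]_{1/2}\le C\delta^{1/2}\lambda$.

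\emph{Step 2.} Fix $\varphi\in C_c^\infty(P)$ with $0\le\varphi\le2$, $(\varphi)_P=1$ and $\|\varphi\|_{C^2}\le C(d)$. By~\cite[Lemmas~A.1 and~A.3]{AK}, transported to~$P$ by the map~$G$,
\[
\Bigl|\fint_P\varphi F\Bigr|\le C[F]_{1/2},\qquad\Bigl|\fint_P(w-(w)_P)\nabla\varphi\cdot F\Bigr|\le C[\nabla w]_{1/2}[F]_{1/2}.
\]
Since $[X]_t<\infty$ for some $t<\frac12$,~\cite[Lemma~2.4]{AK} allows us to test the equation for~$v$ with $\varphi(v-(v)_P)$. Write $v-(v)_P=Z_1\cdot x+w$, so that $(w)_P=0$. Testing also with $\varphi\,Z_1\cdot x$, we obtain
\[
\fint_P\varphi|\bs^{1/2}\nabla v|^2=\fint_P\varphi\,Z_1\cdot\ba\nabla v-\fint_Pw\nabla\varphi\cdot\ba\nabla v.
\]
By Step~1, the right side differs from $Z_1\cdot Z_2$ by at most $C\delta^{1/2}\lambda^2$. So~\eqref{e.Z} yields
\[
\tfrac25\lambda^2\le\tfrac{12}5\lambda+C\delta^{1/2}\lambda^2\le\bigl(\tfrac6{25}+C\delta^{1/2}\bigr)\lambda^2,
\]
which is false for small~$\delta$.
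\end{proof}

\section{Renormalization in high contrast}\label{s.renorm}

The goal of this section is to reach bounded contrast at a polynomial scale.

\begin{theorem}\label{t.entry}
Under the assumptions of Theorem~\ref{t.B}, there is a positive matrix~$\bE$ with $\Theta(\bE)\le100$ and $C^{-1}\Pi^{-1/2}\Id\le\bE\le C\,\Pi^{1/2}\Id$, such that
\[
\E[\bA(\cu_l)]\le2\bE\qquad\text{whenever}\quad3^l\ge\KS^C(1+\Pi)^{C\eta^{-1}\log K_\Psi}.
\]
\end{theorem}

These assumptions are in force throughout the section. In cases~(i) and~(iii), $U$ denotes an arbitrary convex domain. In case~(ii), all domains~$U$ and boxes~$P$ are understood to be cubes with sides parallel to the axes.

\subsection{Concentration in thin domains}

\begin{lemma}\label{l.thin}
Let $P$ be a box, $1\le D\le[U:P]$, and $[P:\cu_0]\ge(27D)^{1/(1-\beta)}$. Let $\{z+P\}_{z\in\mathcal Z}$ be disjoint subsets of~$U$, and let $X_z$ be admissible for $z+P$. Then
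\[
\Bigl\|\frac{|P|}{|U|}\sum_{z\in\mathcal Z}X_z\Bigr\|_2\le C(d)K_\Psi^3D^{-\eta}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} We group the boxes into Euclidean cubes. Let $w$ be the largest width of~$U$ in a coordinate direction, which we label~$e_1$. Choose integers $n$ and~$m$ with
\[
3w/D\le3^n<9w/D,\qquad9D\le3^{m-n}<27D.
\]
The coordinate widths of~$P$ are at most $w/D\le3^{n-1}$. In particular $3^{(1-\beta)n}\ge27D$, which gives $\beta m<n<m$. Also, each $z+P$ lies in a cube $y+\cu_n$ with $y\in3^{n-1}\Z^d$. Assign it to one such~$y$. After splitting the sum into $3^d$ parts according to the class of~$y$ modulo $3^n\Z^d$, and translating each part by an integer vector, we may assume that all the points~$y$ lie in $3^n\Z^d\cap\cu_{m-1}$.

Admissibility is preserved under enlarging the set and under absolutely convex combinations. So the sum takes the form
\[
S=\sum_yw_yS_y,\qquad w_y\coloneqq\frac{|U\cap(y+\cu_n)|}{|U|},
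\]
with $S_y$ admissible for $y+\cu_n$. The domain~$U$ contains two cones over any section $U\cap\{x_1=t\}$ whose heights add up to~$w$. The section therefore has area at most $d|U|/w$, and
\begin{equation}\label{e.slab}
\sum_{y:\,y_1=t}w_y\le\frac{d\,3^n}w\le\frac{9d}D\qquad\text{for every }t.
\end{equation}
By~\eqref{e.Psi}, assumption~\ref{P3} implies that, for any admissible family $\{X'_y\}$,
\begin{equation}\label{e.L2}
\Bigl\|\sum_{y\in3^n\Z^d\cap\cu_m}X'_y\Bigr\|_2\le CK_\Psi^3D^{d-\nu}.
\end{equation}

\emph{Step 2.} Case~(i). Let $\Gamma\coloneqq\{h\in3^n\Z^d\cap\cu_{m-1}:h_1=0\}$, which has at least $D^{d-1}$ elements. For any signs $\epsilon_h$,
\[
\sum_{h\in\Gamma}\epsilon_h\,S\circ T_h=\sum_{y\in3^n\Z^d\cap\cu_m}\ \sum_{h\in\Gamma}\epsilon_hw_{y-h}\,S_{y-h}\circ T_h.
\]
By~\eqref{e.slab} and~\ref{P1}, the inner sum is $9d/D$ times a variable admissible for $y+\cu_n$. By~\eqref{e.L2}, the left side has $L^2$ norm at most $CK_\Psi^3D^{d-1-\nu}$. We square this and average over all choices of signs. The cross terms vanish, and stationarity gives
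\[
D^{d-1}\,\E[S^2]\le CK_\Psi^6D^{2(d-1-\nu)}.
\]
This is the claim, with $\eta=\nu-\frac{d-1}2$.

\emph{Step 3.} In case~(ii), $U$ is a cube, so $w_y\le CD^{-d}$ and~\eqref{e.L2} applies directly. In case~(iii), assumption~\ref{P5} and~\eqref{e.slab} give
\[
\E[S^2]\le CK_\Psi^2D^{-1}\sum_{0\le k\le27D}(1+k)^{-2\eta}\le CK_\Psi^2D^{-2\eta}.\qedhere
\]
\end{proof}

\subsection{The renormalization scheme}

We first fix the parameters. Let $b\coloneqq(1-\gamma)/4$ and $p\coloneqq d/b$, and let $\delta$ be the constant of Proposition~\ref{p.rigid} for the exponent $\gamma+3b$. Choose $j_*\in\N$, and then $\sigma$ and~$\varepsilon$, so that
\begin{equation}\label{e.params}
\sum_{j>j_*}4\delta^{-1}3^{-bj}\le\frac14,\qquad6d\,3^{dj_*}\sigma=\frac\delta4,\qquad\varepsilon=\frac\sigma{4d}.
\end{equation}
By Lemma~\ref{l.crude}, there are $C_0\ge2$ and $r_*=\KS^C$ such that $\bE_0\coloneqq C_0\Pi^{1/2}\Id$ satisfies
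\begin{equation}\label{e.init}
\bigl\||\bA(U)|_{\bE_0}\bigr\|_{2p}\le\varepsilon\max\{1,r_*/[U:\cu_0]\}^\gamma.
\end{equation}
With large constants $C_1$ and~$C_2$ depending only on $(d,\gamma)$, set
\[
T\coloneqq\bigl\lceil8d\sigma^{-1}\log(C_0^2\Pi)\bigr\rceil+1,\qquad N\coloneqq(C_1K_\Psi)^{24/\eta},\qquad r_0\coloneqq r_*(27N^T)^{1/(1-\beta)}.
\]

Given~$\bE_t$, let $\bq_t$ be the matrix $C_2\Pi^{1/4}r_0N^t\,\mm(\bE_t)^{1/2}$ with each entry rounded to a nearest integer. Define
\begin{equation}\label{e.scheme}
P_t\coloneqq\bq_t\cu_0,\qquad\bF_t\coloneqq\E[\bA(P_t)],\qquad\bE_{t+1}\coloneqq\tfrac12(\bE_t+\bF_t).
\end{equation}
We check by induction that
\begin{equation}\label{e.range}
\bE_0^{-1}\le\bE_t\le\bE_0\qquad\text{and}\qquad[P_t:\cu_0]\ge r_0.
\end{equation}
The first property places the eigenvalues of $\mm(\bE_t)$ between $(C_0\Pi^{1/2})^{-1}$ and $C_0\Pi^{1/2}$. For large~$C_2$ it follows that
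\begin{equation}\label{e.shape}
P_t=C_2\Pi^{1/4}r_0N^t\,\mm(\bE_t)^{1/2}G_t\cu_0\qquad\text{with}\quad|G_t-\Id|\le\tfrac12,
\end{equation}
and that the second property holds. Then $\bF_t\le\bE_0$ by~\eqref{e.init}. Jensen's inequality for the matrix inverse and~\eqref{e.sub} give $\bF_t\ge(\bF_t)_*\ge\bE_0^{-1}$. So the first property holds for $t+1$.

In case~(ii), the same induction shows that $\bE_t$ and~$\bF_t$ commute with $\operatorname{diag}(O,O)$ for every signed permutation matrix~$O$. Hence $\mm(\bE_t)$ is scalar and $P_t$ is a cube, as our convention requires.

\subsection{One renormalization step}

Let $Y_t(U)\coloneqq|\bA(U)|_{\bE_t}$. Since $\bE_{t+1}\ge\frac12\bE_t$, we have $Y_{t+1}\le2Y_t$.

\begin{proposition}\label{p.step}
If $C_1$ is large enough, then for every $t\le T$,
\begin{equation}\label{e.H}
[U:P_t]\ge N^{-1/4}\quad\Longrightarrow\quad\|(Y_t(U)-1)_+\|_p\le\varepsilon.
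\end{equation}
\end{proposition}

\begin{proof}
For $t=0$ this follows from~\eqref{e.init} and~\eqref{e.range}. Let $t<T$ and assume~\eqref{e.H} for all indices $i\le t$. For these~$i$ we have $\bF_i\le(1+\varepsilon)\bE_i$, hence $\bE_{i+1}\le2\bE_i$. By~\eqref{e.m.stable} and~\eqref{e.shape},
\begin{equation}\label{e.nested}
[P_{i+1}:P_i]\ge c(d)N\ge N^{1/2}.
\end{equation}

\emph{Step 1.} We show that, for $i\le t$ and every~$U$,
\begin{equation}\label{e.small}
\|Y_i(U)\|_p\le4\min\{1,[U:P_i]\}^{-(\gamma+b)}.
\end{equation}
Let $x\coloneqq\min\{1,[U:P_i]\}$ and let $k\ge0$ be the least integer with $xN^{k/2}\ge1$. Since $N\ge2^{2/b}$, we have $2^k\le2x^{-b}$. If $k\le i$, then $[U:P_{i-k}]\ge1$ by~\eqref{e.nested}, and so $\|Y_i(U)\|_p\le2^k\|Y_{i-k}(U)\|_p\le4x^{-b}$. If $k>i$, we use $[U:\cu_0]\ge xr_*$ and~\eqref{e.init} to get $\|Y_i(U)\|_p\le2^ix^{-\gamma}\le2x^{-\gamma-b}$.

\emph{Step 2.} We show that, if $i\le t$ and $1\le D\le\min\{[U:P_i],N^T\}$, then there is a random variable $W\ge0$ with
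\begin{equation}\label{e.average}
\bA(U)\le\bF_i+W\bE_i\qquad\text{and}\qquad\E[W]\le CK_\Psi^3D^{-\eta/2}.
\end{equation}
Apply~\eqref{e.sub} to the decomposition of Lemma~\ref{l.whitney} with $P=P_i$. By~\eqref{e.small}, the cells of positive generation contribute a term whose $|\cdot|_{\bE_i}$ norm has mean at most
\[
CD^{-1}\sum_{j\ge1}3^{-j}3^{(\gamma+b)j}\le CD^{-1}.
\]
The cells~$V$ of generation zero are integer translates of~$P_i$. We truncate their matrices as in~\eqref{e.trunc}, with $\bE=\bE_i$ and $\tau=D^{\eta/2}$. The truncation error is at most $Y_i(V)\mathbf 1_{\{Y_i(V)>\tau\}}$, which has mean at most~$16/\tau$ by~\eqref{e.small}. By stationarity, $\E[\bB_\tau(V)]\le\bE_i^{-1/2}\bF_i\bE_i^{-1/2}$. Finally Lemma~\ref{l.thin}, which applies by~\eqref{e.range}, gives
\[
\E\Bigl|\frac{|P_i|}{|U|}\sum_V\bigl(\bB_\tau(V)-\E[\bB_\tau(V)]\bigr)\Bigr|\le C\tau K_\Psi^3D^{-\eta}.
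\]
The sum of these three errors is the variable~$W$ in~\eqref{e.average}.

\emph{Step 3.} Let $[U:P_{t+1}]\ge N^{-1/4}$ and $Y\coloneqq Y_{t+1}(U)$. For $1\le k\le t+1$ we have $[U:P_{t+1-k}]\ge N^{k/4}$ by~\eqref{e.nested}. Step~2, with $i=t+1-k$ and $D=N^{k/4}$, provides variables $W_k$ such that
\[
Y\le2^k(2+W_k),\qquad\E[W_k]\le\omega^k,\qquad\omega\coloneqq CK_\Psi^3N^{-\eta/8}=CC_1^{-3}.
\]
For $k=1$ we have more. The inequality $\bF_t\le(1+\varepsilon)\bE_t$ implies $\bF_t\le(1+\frac\varepsilon2)\bE_{t+1}$, so that $Y\le1+\frac\varepsilon2+2W_1$. Markov's inequality and~\eqref{e.init} now give
\[
\P\bigl[Y>1+\tfrac34\varepsilon\bigr]\le\frac{8\omega}\varepsilon,\qquad\P[Y>3\cdot2^k]\le\omega^k\quad(1\le k\le t+1),\qquad\|Y\|_{2p}\le2^{t+1}.
\]
We split according to the size of~$Y$, and use H\"older's inequality on $\{Y>3\cdot2^{t+1}\}$. This yields
\[
\|(Y-1)_+\|_p\le\frac34\varepsilon+6\Bigl(\frac{8\omega}\varepsilon\Bigr)^{1/p}+6\sum_{k=1}^t\bigl(2\omega^{1/p}\bigr)^k+\bigl(2\omega^{1/(2p)}\bigr)^{t+1}.
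\]
The right side is at most~$\varepsilon$ once $\omega$ is small in terms of $\varepsilon$ and~$p$ alone, which holds for large~$C_1$.
\end{proof}

\subsection{From high contrast to bounded contrast}

\begin{proof}[Proof of Theorem~\ref{t.entry}]
We claim that $\bF_t\ge(1-\sigma)\bE_t$ for some $t<T$. Otherwise, since $\bF_t\le(1+\varepsilon)\bE_t$, we would have
\[
\frac{\det\bE_{t+1}}{\det\bE_t}\le\Bigl(1-\frac\sigma2\Bigr)\Bigl(1+\frac\varepsilon2\Bigr)^{2d}\le e^{-\sigma/4}\qquad\text{for all }t<T.
\]
By the choice of~$T$, this contradicts the bound $\det\bE_T/\det\bE_0\ge(C_0^2\Pi)^{-2d}$ from~\eqref{e.range}.

Fix such a~$t$ and let $\bE\coloneqq\bE_t$ and $P\coloneqq P_t$. We show that~\eqref{e.flat} has positive probability. Write $\bB_V\coloneqq\bE^{-1/2}\bA(V)\bE^{-1/2}-\Id$. Separating the positive and negative eigenvalues gives
\[
|\bB_V|\le4d\,(Y_t(V)-1)_+-\operatorname{tr}\bB_V.
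\]
We may assume $3^{j_*}\le N^{1/4}$. For $j\le j_*$, Proposition~\ref{p.step} and subadditivity then give
\[
\avg_{V\in\cD_j(P)}\E|\bB_V|\le4d\varepsilon-\operatorname{tr}\E[\bB_P]\le3d\sigma.
\]
By~\eqref{e.params} and a union bound,~\eqref{e.flat} holds for all $j\le j_*$ outside an event of probability at most~$\frac14$.

For $j>j_*$ we have $\delta3^{(\gamma+3b)j}\ge1$ and $|\bB_V|\le\max\{1,Y_t(V)\}$. By~\eqref{e.small},
\[
\E\Bigl[\max_{V\in\cD_j(P)}Y_t(V)\Bigr]\le3^{dj/p}\cdot4\cdot3^{(\gamma+b)j}=4\cdot3^{(\gamma+2b)j}.
\]
By~\eqref{e.params},~\eqref{e.flat} holds for all $j>j_*$ outside another event of probability at most~$\frac14$. Proposition~\ref{p.rigid} therefore gives $\Theta(\bE)\le100$.

The bounds on~$\bE$ are in~\eqref{e.range}. If $3^l\ge C\,\Pi^{1/2}r_0N^T$, then $\cu_l\supseteq P$, and~\eqref{e.H} gives $\E[\bA(\cu_l)]\le2\bE$. It remains to note that $T\log N\le C\eta^{-1}\log K_\Psi\log(1+\Pi)$.
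\end{proof}

\section{Quantitative homogenization}\label{s.quant}

We now deduce Theorem~\ref{t.B}. We use the following result, from~\cite[Theorem~4.1 and Section~4.1]{AK}. Assume \ref{P1}--\ref{P3} with $\nu>\gamma$, but with the matrix in~\eqref{e.P2} replaced by a positive matrix~$\bE$. Then, for constants $C<\infty$ and $\kappa\in(0,1]$ depending only on~$d$ and a lower bound for~$\alpha$,
\begin{equation}\label{e.AK41}
\Ahom\le\E[\bA(\cu_m)]\le\bigl(1+6\cdot3^{-\kappa(m-m_*)}\bigr)\Ahom\quad\text{for }m\ge m_*\coloneqq C\log(|\bE|K_\Psi\KS)\log(1+\Theta(\bE)).
\end{equation}
Here we have bounded the aspect ratio in that theorem by~$|\bE|^2$, and its intrinsic ellipticity ratio by~$\Theta(\bE)$, using the last inequality of~\eqref{e.normal}.

\subsection{Quenched bounds on the coarse-grained matrices}

The next lemma is a variant of~\cite[Lemma~2.12 and Corollary~4.3]{AK}. We will apply it twice.

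\begin{lemma}\label{l.quenched}
Assume \ref{P1}--\ref{P3} with $\nu>\gamma$. Let $\rho\in(\gamma,1)$, $\kappa\in(0,1]$, $L_0\ge K_\Psi$ and $\bE\ge2\Pi^{1/2}L_0^{-1}\Id$, and suppose that
\begin{equation}\label{e.annealed}
\E[\bA(\cu_l)]\le\bigl(1+(3^l/L_0)^{-\kappa}\bigr)\bE\qquad\text{whenever }3^l\ge L_0.
\end{equation}
There exist $C<\infty$ and $\theta>0$, depending only on~$d$ and lower bounds for $\alpha$, $\rho-\gamma$ and~$\kappa$, and a random variable $\X\ge1$ satisfying~\eqref{e.tail} for every $L\ge L_0^C$, such that $3^m\ge\X$ implies
\begin{equation}\label{e.quenched}
\bA(z+\cu_k)\le\bigl(1+L_0^{-1}(3^m/\X)^{-\theta}3^{\rho(m-k)}\bigr)\bE\qquad\text{for all }k\le m,\ z\in3^k\Z^d\cap\cu_m.
\end{equation}
\end{lemma}

\begin{proof}
We will choose $\theta$ small and then $C_3$ large. The constants~$C$ below depend on neither. Let $m\ge n\ge C_3\log_3L_0$ be integers, and set
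\[
\delta\coloneqq L_0^{-1}3^{-\theta(m-n)},\qquad u\coloneqq\log_3(L_0/\delta),\qquad h\coloneqq\Bigl\lceil\frac u{\rho-\gamma}\Bigr\rceil,\qquad l\coloneqq\Bigl\lceil\beta m+\frac{2u}\kappa\Bigr\rceil.
\]
Then $\beta m<l<m-h$ and $\E[\bA(\cu_l)]\le(1+\frac\delta2)\bE$. Let $\mathcal B_{m,n}$ be the event that $\cS\le3^m$ and that $\bA(z+\cu_k)\not\le(1+\delta3^{\rho(m-k)})\bE$ for some $k\le m$ and $z\in3^k\Z^d\cap\cu_m$.

On $\{\cS\le3^m\}$ we have $\bA(z+\cu_k)\le L_03^{\gamma(m-k)}\bE$. By the choice of~$h$, the scales $k\le m-h$ cannot cause~$\mathcal B_{m,n}$. Moreover, the truncation~\eqref{e.trunc} with $\tau\coloneqq L_03^{\gamma(m-l)}$ has no effect on the triadic subcubes of side~$3^l$. For $m-h<k\le m$, we use subadditivity down to scale~$l$ and apply~\ref{P3} to each entry of the truncated matrices, with $t\coloneqq3^{\mu m-Cu}\ge1$. Since $(\nu-\gamma)(m-l)\ge\mu m-Cu$, the constant in~$t$ can be chosen so that the resulting fluctuation satisfies
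\[
12d\,\tau t\,3^{-\nu(k-l)}\le12d\,L_03^{\nu h}3^{-(\nu-\gamma)(m-l)}t\le\tfrac12\delta.
\]
A union bound over $k$, $z$ and the entries gives $\P[\mathcal B_{m,n}]\le3^{Cu}/\Psi(3^{\mu m-Cu})$.

Put $t_n\coloneqq(3^nL_0^{-C_3})^\mu\ge1$, and recall that $u=2\log_3L_0+\theta(m-n)$ and $K_\Psi\le L_0$. For small~$\theta$ and large~$C_3$ we have $3^{\mu m-Cu}\ge K_\Psi Bt_n$ with $B\coloneqq3^{Cu}3^{\theta(m-n)}/(1-3^{-\theta})$. So~\eqref{e.Psi} yields
\[
\P[\mathcal B_{m,n}]\le\frac{(1-3^{-\theta})3^{-\theta(m-n)}}{\Psi(t_n)},\qquad\text{hence}\qquad\P\Bigl[\bigcup_{m\ge n}\mathcal B_{m,n}\Bigr]\le\frac1{\Psi(t_n)}.
\]
Let $n_*$ be the least $n\ge C_3\log_3L_0$ for which this union does not occur. Then $\X\coloneqq\max\{\cS,3^{n_*}\}$ satisfies~\eqref{e.quenched}, and it satisfies~\eqref{e.tail} for every $L\ge3L_0^{C_3}$.
\end{proof}

\subsection{Proof of the upper bound}

\begin{proof}[Proof of Theorem~\ref{t.B}]
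Call a length \emph{polynomial} if it is bounded by the right side of~\eqref{e.L} for some allowed constant~$C$.

\emph{Step 1.} We prove~\eqref{e.annealed} with $\bE=\Ahom$ and a polynomial~$L_0$. Let $\bE$ be the matrix from Theorem~\ref{t.entry}. Apply Lemma~\ref{l.quenched} to~$2\bE$, with $\kappa=1$ and the exponent $\gamma'\coloneqq\frac12(\gamma+\min\{\nu,1\})$. We get a random variable~$\X_1$, satisfying~\eqref{e.tail} with a polynomial length~$3^{n_0}$, such that $3^m\ge\X_1$ implies $\bA(z+\cu_k)\le4\cdot3^{\gamma'(m-k)}\bE$ for all triadic subcubes of~$\cu_m$.

The dilated field $\ba(3^{n_0}\cdot)$ satisfies~\ref{P1} and~\ref{P3} with unchanged parameters. It satisfies~\ref{P2} with the matrix~$4\bE$, the exponent $\gamma'<\nu$ and the scale $3^{-n_0}\X_1$. As tail function for this scale we take $1$ for $t<1$, and $\max\{1,\frac12\min\{\Psi(t^\mu),\Psi_\cS(t)\}\}$ for $t\ge1$. By~\eqref{e.Psi}, its constant is at most $(K_\Psi\KS)^C$. Since $\Theta(4\bE)\le1600$, the estimate~\eqref{e.AK41} holds for the dilated field with $m_*\le C\log(\Pi K_\Psi\KS)$. Undoing the dilation proves the claim.

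\emph{Step 2.} By Lemma~\ref{l.crude} and $\Ahom=\Ahom_*$, we have $C^{-1}\Pi^{-1/2}\Id\le\Ahom\le C\,\Pi^{1/2}\Id$. Enlarge~$L_0$ so that $L_0\ge C\,\Pi K_\Psi$ with $C$ large. Lemma~\ref{l.quenched}, applied to~$\Ahom$ with $\rho=s+\frac\gamma2$, gives~$\X$ and the first two statements of the theorem.

\emph{Step 3.} We pass to the coordinates~\eqref{e.tilde}. Let $3^m\ge\X$, let $z+\cu_k$ be a triadic subcube of~$\cu_m$, and let $V\coloneqq Q(z+\cu_k)$. Since $\Id\le Q\le C\,\Pi^{1/2}\Id$, we have $[V:\cu_k]\ge c(d)$ and $V\subseteq\cu_{m+n_1}$ with $3^{n_1}\le C\,\Pi^{1/2}$. Decompose~$V$ into triadic cubes by Lemma~\ref{l.whitney} and apply~\eqref{e.quenched} in~$\cu_{m+n_1}$. As $\rho<1$, this gives
\[
\bA(V)\le\bigl(1+CL_0^{-1/2}(3^m/\X)^{-\theta}3^{\rho(m-k)}\bigr)\Ahom.
\]
Let $\tilde\bA$ denote the coarse-grained matrices of~$\tilde\ba_1$. By~\eqref{e.change} and $\rho<2s$,
\begin{equation}\label{e.Em}
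\mathcal E_m^2\coloneqq\sum_{k\le m}3^{-2s(m-k)}\max_{z\in3^k\Z^d\cap\cu_m}\bigl|(\tilde\bA(z+\cu_k)-\Id)_+\bigr|\le CL_0^{-1/2}(3^m/\X)^{-\theta}.
\end{equation}
In particular, $\sum_{3^m\ge\X}\mathcal E_m$ is smaller than any prescribed constant if $L_0$ is large.

By~\cite[Remark~5.2]{AK}, $\mathcal E_m$ bounds the quantity $\mathcal E_{s,2}(\cu_m;\tilde\ba_1,\Id)$ of that paper, so two of its deterministic results apply. By~\cite[Proposition~5.3]{AK}, if $2r\le3^m<6r$, then the left side of the Dirichlet estimate is at most $C(U,s,d)\,\mathcal E_m(1+\mathcal E_m)\|\nabla g\|_{H^s(U)}$. By~\cite[Proposition~5.10]{AK}, if $\sum_{k=n}^m\mathcal E_k\le c(s,d)$, then the mean energy over~$\cu_n$ of any $\tilde\ba_1$-harmonic function in~$\cu_m$ is at most $C(s,d)$ times its mean energy over~$\cu_m$. With~\eqref{e.Em}, and after comparing balls with cubes, these are the last two statements of the theorem.
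\end{proof}

\section{A medium with a quasi-polynomial length scale}\label{s.example}

In this section we prove Theorems~\ref{t.C} and~\ref{t.A}. Constants depend only on~$d$, and $\Pi$ is large. We write $x=(x_1,x')\in\R\times\R^{d-1}$.

\subsection{The construction}

With small constants $c_0,c_1>0$, to be chosen in this order, let
\[
M\coloneqq\Pi^{1/4},\quad H\coloneqq\Pi^3,\quad n\coloneqq\lfloor c_1\log\Pi\rfloor,\quad\ell_j\coloneqq M^j,\quad W_j\coloneqq\{|x_1|<H\ell_j,\ |x'|<\ell_j\}.
\]
For each \emph{level} $j\in\{0,\dots,n\}$, take an independent Poisson process of intensity $c_0/|W_j|$, and discard every point~$z$ which has another point of the process in $z+10W_j$. Each remaining point~$z$ carries a \emph{cable}, made of the two \emph{wires}
\[
z+3\epsilon\ell_je_2+W_j,\qquad\epsilon\in\{-1,1\}.
\]
We call $\epsilon$ the \emph{label} of the wire. The wires of one level remain disjoint when they are doubled about their centers.

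Give each cable a uniform sign $\epsilon_z$ and a uniform phase $\vartheta_z\in[0,2)$, all independent. For $j<n$, the \emph{stations} of the cable are the points
\[
z_k\coloneqq z+(\vartheta_z+k)\ell_{j+1}e_1,\qquad k\in\Z.
\]
The \emph{gap} at~$z_k$ is the slab $\{|(x-z_k)\cdot e_1|\le\ell_{j+1}/8\}$. To \emph{cut} a wire at~$z_k$ is to remove this gap from it.

We define open sets $\cC_n,\dots,\cC_0$ by downward recursion. The set~$\cC_n$ is the union of the wires of level~$n$. For $j<n$, the set~$\cC_j$ is what remains of the wires of level~$j$ after one wire is cut at each station~$z_k$, namely the wire with label
\begin{equation}\label{e.rule}
\begin{cases}
-\epsilon_z&\text{if $k$ is odd and }z_k\notin\cC_{j+1},\\
\phantom{-}\epsilon_z&\text{otherwise.}
\end{cases}
\end{equation}
Thus one wire of each cable is unbroken inside~$\cC_{j+1}$, while outside~$\cC_{j+1}$ both are cut into short pieces. The coefficient field is
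\[
\ba\coloneqq a\,\Id,\qquad a\coloneqq1+(\Pi-1)\mathbf 1_{\cC_0}.
\]
Its law is invariant under all translations and under the reflection $x_1\mapsto-x_1$.

\subsection{The mixing condition}

\begin{lemma}\label{l.mixing}
The field~$\ba$ has the mixing property stated in Theorem~\ref{t.C}.
\end{lemma}

\begin{proof}
Fix $r\ge1$. Let $j$ be the least index in $\{0,\dots,n-1\}$ with $r\le\ell_{j+1}/2$, and let $j=n$ if there is none. In either case $\ell_j\le2r$. For $j<n$, let $a^{(j)}$ be the field obtained by always cutting the wire with label~$\epsilon_z$ at level~$j$, and following~\eqref{e.rule} at the lower levels. Let $a^{(n)}\coloneqq a$. The value $a^{(j)}(x)$ is determined by the marked Poisson points in $x+CW_j$.

\emph{Step 1.} Let $F$ be a union of slabs $I\times\R^{d-1}$ with $|I|=r$, at mutual distance at least~$10Hr$. We claim that $a|_F$ and $a^{(j)}|_F$ have the same law. We may assume that $j<n$.

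By~\eqref{e.rule}, whether $x\in\cC_i$ is determined by the data of level~$i$ and by $\cC_{i+1}$ at one station, whose first coordinate is within $\ell_{i+1}/8$ of~$x_1$. Hence $a|_F$ is a function of the data of the levels below~$j$ and of $\cC_j\cap F'$, where $F'$ is obtained by widening each slab by $\ell_j/4$ on both sides. A cable of level~$j$ meets at most one of the widened slabs. That slab meets at most one of its gaps, because its width is less than $\frac34\ell_{j+1}$.

Condition on everything except the signs of level~$j$. This fixes~$\cC_{j+1}$. The set $\cC_j\cap F'$ then depends on at most one label per cable, that of the wire cut at this gap. The label is $\epsilon_z$ times a sign which is fixed by the conditioning. So these labels are independent and uniform, exactly as they are for~$a^{(j)}$. This proves the claim.

\emph{Step 2.} Divide a cube into $N^d$ subcubes of side~$r$, and let $X_z$ be centered variables, bounded by one, each depending on the field in one subcube. Color the subcubes according to their first index modulo $\lceil CH\rceil$ and their other indices modulo~$\lceil C\rceil$. By Step~1 and the locality of~$a^{(j)}$, variables of the same color are independent. At most $C\min\{N,H\}$ colors occur. By Hoeffding's inequality for each color, and the triangle and Cauchy--Schwarz inequalities over the colors, $\avg_zX_z$ has sub-Gaussian norm at most
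\[
CN^{-d/2}\min\{N,H\}^{1/2}\le CH^\eta N^{-\frac{d-1}2-\eta}\qquad\text{for every }\eta\in[0,\tfrac12].
\]
This is~\ref{P3} with the stated~$\Psi$, which is a tail function with $K_\Psi=CH^\eta$.
\end{proof}

\subsection{The homogenized matrix}

For a wire $W=w+W_j$, fix a smooth cutoff $\chi_W$ which equals one on $w+\frac32W_j$ and is supported in $w+2W_j$. We obtain all of them from a single function by translating and scaling, so that $|\partial_1\chi_W|\le C/(H\ell_j)$ and $|\nabla\chi_W|\le C/\ell_j$. The map
\[
\pi(x)\coloneqq x-\sum_{W\text{ of level }0}\chi_W(x)\,(0,x'-w')
\]
projects each wire of level zero onto its axis. It satisfies $|\pi(x)-x|\le2$, $|\nabla\pi|\le C$ and $\pi(\cC_0)\subseteq\cC_0$.

\begin{lemma}\label{l.ahom}
We have $\ahom=\operatorname{diag}(\bar a_{11},\ahom')$, where $\Id\le\ahom'\le C\,\Id$ with $C$ independent of~$c_0$. Moreover, if $c_1$ is small enough, then $\Pi^{15/16}\le\bar a_{11}\le\Pi$.
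\end{lemma}

\begin{proof}
The block structure follows from the reflection symmetry. Recall that $e\cdot\ahom e$ is the minimum of $\E[a|\nabla u|^2]$ over stationary gradient fields with $\E[\nabla u]=e$. In particular $\Id\le\ahom\le\Pi\,\Id$. For $e\perp e_1$, the competitor $u=e\cdot\pi$ has zero gradient on~$\cC_0$, which gives $\ahom'\le C\,\Id$.

\emph{Step 1.} We construct a weight supported in~$\cC_0$. Let
\[
g_j(x)\coloneqq\sum_{z\text{ of level }j}\zeta_j(x-z+3\epsilon_z\ell_je_2),\qquad G_j\coloneqq\prod_{i=j}^ng_i,\qquad G_{n+1}\coloneqq1,
\]
where $\zeta_j\ge0$ is a fixed smooth bump, rescaled to be supported in $\frac12W_j$ and normalized so that $\E[g_j]=1$. The fields~$g_j$ are independent, with $0\le g_j\le C$ and $|\partial_1g_j|\le C/(H\ell_j)$.

We claim that $G_j(x)\ne0$ implies $B_{\ell_j/2}(x)\subseteq\cC_j$. Indeed, $g_j(x)\neq0$ places this ball inside a wire with label~$-\epsilon_z$, which settles the case $j=n$. For $j<n$, any station of this cable whose gap meets the ball is within distance $\ell_{j+1}/8+5\ell_j<\ell_{j+1}/2$ of~$x$. By downward induction it lies in~$\cC_{j+1}$, so by~\eqref{e.rule} it is the other wire that is cut there. This proves the claim. In particular $a=\Pi$ wherever $G_0\ne0$.

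\emph{Step 2.} Let $\nabla u$ be the minimizer for $e=e_1$, so that $\E|\nabla u|^2\le\Pi$. We show that $\E[G_0\partial_1u]\ge\frac12$. Put
\[
F_j\coloneqq G_j-G_{j+1}=(g_j-1)G_{j+1},\qquad\overline F_j\coloneqq\fint_0^{\Pi^2\ell_j}F_j(\cdot+te_2)\,dt.
\]
The variables $F_j(x)$ and $F_j(x+te_2)$ are centered, and they are uncorrelated for $|t|\ge C\ell_j$. Hence $\|\overline F_j\|_2\le C^n\Pi^{-1}$. Since $\nabla u$ is curl-free, stationarity gives
\[
\Bigl|\frac d{dt}\E\bigl[F_j(\cdot+te_2)\,\partial_1u\bigr]\Bigr|=\bigl|\E\bigl[\partial_1F_j(\cdot+te_2)\,\partial_2u\bigr]\bigr|\le\frac{C^n\Pi^{1/2}}{H\ell_j}.
\]
As $H=\Pi^3$, these two estimates yield $|\E[F_j\partial_1u]|\le C^n\Pi^{-1/2}$. Summing over~$j$ and using $\E[\partial_1u]=1$ proves the claim, for small~$c_1$. By Step~1,
\[
\tfrac12\le\E[G_0\partial_1u]\le C^n\bigl(\Pi^{-1}\E[a|\nabla u|^2]\bigr)^{1/2}=C^n(\bar a_{11}/\Pi)^{1/2}.
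\]
This gives $\bar a_{11}\ge\Pi^{15/16}$ if $c_1$ is small.
\end{proof}

\subsection{Collapsing the conducting phase}

Away from~$\cC_n$ the medium conducts far less than~$\bar a_{11}$ suggests. The next lemma provides the test functions which show this.

\begin{lemma}\label{l.collapse}
There is a smooth random map $\Phi:\R^d\to\R^d$ with
\[
|\Phi(x)\cdot e_1-x_1|\le4\ell_n,\qquad|\Phi(x)'-x'|\le2,\qquad|\nabla\Phi|\le C^nM,
\]
such that $\nabla\Phi(x)=0$ for every $x\in\cC_0$ with $\dist(x,\cC_n)>2\ell_n$.
\end{lemma}

\begin{proof}
Let $W$ be a wire of level $j<n$. Its \emph{nominal gaps} are the gaps at the even stations if its label is~$\epsilon_z$, and those at the odd stations otherwise. Choose a smooth $f_W:\R\to\R$ with $|f_W(t)-t|\le2\ell_{j+1}$ and $0\le f_W'\le C$, such that $f'_W$ vanishes except within distance $\ell_{j+1}/16$ of the midpoints of the nominal gaps. Define
\[
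\Phi_j(x)\coloneqq x+\sum_{W\text{ of level }j}\chi_W(x)\bigl(f_W(x_1)-x_1\bigr)e_1,\qquad\Gamma_0\coloneqq\mathrm{id},\qquad\Gamma_{j+1}\coloneqq\Phi_j\circ\Gamma_j.
\]
These maps change only the first coordinate. We have $|\Gamma_j(x)-x|\le4\ell_j$, $|\partial_1\Phi_j|\le C$ and $|\nabla\Phi_j|\le CM$. The chain rule gives $|\nabla\Gamma_{j+1}|\le C|\nabla\Gamma_j|+CM$, so $|\nabla\Gamma_n|\le C^nM$.

We claim that $\partial_1\Gamma_n(x)=0$ if $x\in\cC_0$ and $\dist(x,\cC_n)>\ell_n$. Set $y^0\coloneqq x$. Suppose that $y^j\in\cC_j$ has been defined, with $j<n$, and that it lies in a nominal gap of its wire. Then this wire was not cut there. By~\eqref{e.rule}, this can happen only if the station belongs to~$\cC_{j+1}$, and we let $y^{j+1}$ be that station. Each step moves by at most $\ell_{j+1}/8$ along~$e_1$ and by at most $4\ell_j$ transversally, so
\[
|y^j_1-x_1|\le\ell_j/4\qquad\text{and}\qquad|(y^j)'-x'|\le\ell_j/4.
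\]
The sequence therefore cannot reach~$\cC_n$. It stops at some $j<n$, with $y^j$ in a wire~$W$ and outside the nominal gaps of~$W$. The point $\Gamma_j(x)$ is within $5\ell_j<\ell_{j+1}/16$ of~$y^j$ along~$e_1$, and within $\ell_j/4$ transversally. Near $\Gamma_j(x)$ we thus have $\chi_W=1$ and $f'_W=0$. Hence $\partial_1\Phi_j(\Gamma_j(x))=0$, and the claim follows from the chain rule.

Finally let $\Phi\coloneqq\Gamma_n\circ\pi$. On~$\cC_0$ we have $\nabla\pi=e_1\otimes e_1$, so the claim, applied at~$\pi(x)$, gives $\nabla\Phi(x)=0$.
\end{proof}

\subsection{Proofs of the lower bound and of the threshold}

\begin{proof}[Proof of Theorem~\ref{t.C}]
The mixing property is Lemma~\ref{l.mixing}. Let $r\coloneqq\ell_n=\Pi^{n/4}\ge\exp(c\log^2\Pi)$. By Lemma~\ref{l.ahom}, the matrix in~\eqref{e.tilde} is $Q=\operatorname{diag}(Q_{11},Q')$ with $\Pi^{1/4}\le Q_{11}\le\Pi^{1/2}$ and $\Id\le Q'\le C\,\Id$. Therefore $\dist(E_r,\cC_n)>2r$ unless the Poisson process of level~$n$ has a point in~$CW_n$, where $C$ does not depend on~$c_0$. We fix~$c_0$ so that this has probability at most~$\frac12$, and we work on the complementary event.

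Let $u$ solve $\nabla\cdot a\nabla u=0$ in~$E_r$ with boundary values~$x_1$. By minimality, $\fint_{E_r}a|\nabla u|^2\le\Pi$. Fix $\varphi_0\in C_c^\infty(B_{1/2})$ with $(\varphi_0)_{B_1}=1$, and set
\[
\varphi(x)\coloneqq\varphi_0(Q^{-1}x/r),\qquad\psi(x)\coloneqq\varphi(\Phi(x))\,\bigl(x_1-\Phi(x)\cdot e_1\bigr).
\]
By Lemma~\ref{l.collapse}, $|Q^{-1}(\Phi(x)-x)|\le6r\,\Pi^{-1/4}$. Hence $\psi\in C_c^\infty(E_r)$ and $|\varphi\circ\Phi-\varphi|\le C\,\Pi^{-1/4}$. The same lemma gives $|\nabla\psi|\le C^n\Pi^{1/4}$ everywhere, and $\nabla\psi=(\varphi\circ\Phi)e_1$ on $\cC_0\cap E_r$. Considering the two phases separately, we find that
\[
a^{1/2}|\varphi e_1-\nabla\psi|\le C^n\Pi^{1/4}\quad\text{in }E_r.
\]
We test the equation with~$\psi$ and obtain, for small~$c_1$,
\[
\Bigl|\fint_{E_r}\varphi\,a\,\partial_1u\Bigr|=\Bigl|\fint_{E_r}(\varphi e_1-\nabla\psi)\cdot a\nabla u\Bigr|\le C^n\Pi^{3/4}\le\Pi^{13/16}\le\Pi^{-1/8}\,\bar a_{11}.
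\]
The flux is thus a vanishing fraction of its homogenized value. In the coordinates~\eqref{e.tilde} we have $u_{e_1}(y)=u(rQy)/(rQ_{11})$, and the last display implies
\[
\Bigl|\fint_{B_1}\varphi_0\,e_1\cdot(\tilde\ba_r\nabla u_{e_1}-e_1)\Bigr|\ge1-\Pi^{-1/8}.
\]
Hence $\Err(r)\ge c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.A}]
The fields in question satisfy~\ref{P2} with $\gamma=0$, $\cS=0$, $\Psi_\cS(t)=e^t$ and $\KS=3$. For $\nu>\frac{d-1}2$, the upper bound follows from Theorem~\ref{t.B} with $s=\frac14$ and from~\eqref{e.Psi}. For $\nu\le\frac{d-1}2$, it is the result of~\cite{AK}. Explicitly,~\eqref{e.AK41} gives~\eqref{e.annealed} with $\bE=\Ahom$ and $L_0=\exp(C\log^2\Pi)$, and Steps~2 and~3 of the proof of Theorem~\ref{t.B} apply without change.

For $\nu\le\frac{d-1}2$, the lower bound is Theorem~\ref{t.C} with $\eta=0$. For $\nu>\frac{d-1}2$, take the periodic scalar field equal to~$\Pi$ on $\Z^d+B_{1/4}$ and to~$1$ elsewhere. It is deterministic, so~\ref{P3} holds, and $\ahom$ is a scalar bounded by~$C(d)$. Let $r\in\N$ and let $u$ be the solution in~$B_r$ with boundary values~$x_1$. The sphere $\partial B_r$ passes through the center $re_2$ of an inclusion, and the trace inequality in this inclusion gives
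\[
\int_{B_r}a\,\partial_1u=\int_{B_r}a|\nabla u|^2\ge c\,\Pi.
\]
Testing the flux against a constant, we get $\Err(r)\ge c\,\Pi r^{-d}-C$. Therefore $L_*(\Pi)\ge c\,\Pi^{1/d}$.
\end{proof}

\end{document}
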